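# The interaction of gaps in dimer systems on non-bipartite lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a non-bipartite lattice a gap in a sea of dimers has no charge, only a parity. We determine the asymptotics of the correlation of any finite number of gaps, of arbitrary shapes and in arbitrary position, on every doubly periodic planar graph whose characteristic polynomial has either no zero on the unit torus or a single nondegenerate one. These are the two cases that Kenyon, Sun and Wilson conjectured to occur for non-bipartite graphs. In the first case the correlation converges exponentially fast to the product of the correlations of the individual gaps, and an explicit inequality decides whether odd gaps are free or confined. This remains true under weak interactions between the dimers. In the second case the square of the correlation is asymptotically a sum of Coulomb products, two monomers have exponent $1/4$, and the multiplicative constant again factors over the gaps. In particular, monomers on the triangular lattice are deconfined in every direction.

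## Introduction

In 1963 Fisher and Stephenson [12] asked how the number of dimer coverings of a large piece of the square lattice depends on the positions of two removed vertices. Hartwig [14] answered this along a diagonal, and Dubédat [10] in all directions. Ciucu [6] extended the question to finite families of gaps and conjectured that they behave like electric charges. For defect clusters on a diagonal of the square lattice, he proved in [7] a *strong superposition principle*,
$$\omega(O_1,\dots,O_r)\sim\prod_i\omega(O_i)\prod_{i<j}\operatorname{d}(O_i,O_j)^{\frac12q_iq_j},$$
where the charge $q_i$ is the excess of white over black vertices in $O_i$.

Without a bipartition there is no charge, and much less is known. Computations of Fendley, Moessner and Sondhi [11] and simulations of Krauth and Moessner [18] indicated that on the triangular lattice the correlation of two monomers tends to a positive constant. This is called *deconfinement*. Basor and Ehrhardt [2] proved it for two monomers in adjacent rows, and Basor and Bleher [1] found the rate of convergence. Their method, based on block Toeplitz determinants, is tied to this arrangement. Recently Shou et al. [20] studied a phase transition on a weighted triangular lattice, found Ising exponents numerically, and asked for a general classification of non-bipartite dimer models.

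We give such a classification in terms of the interaction of gaps (Theorems 2.1 and 2.2). There are three regimes: odd gaps are free, or confined, or critical. The strong superposition principle has a counterpart in each of them, valid for any number of gaps and uniformly in their positions. The first two regimes persist when a weak interaction destroys the Pfaffian structure (Theorem 2.3). The hypothesis of the theorems is the condition on the characteristic polynomial conjectured in [16]. We do not prove that conjecture, but we check it directly on the lattices of [11] and [20].

Another point of contact is the Ising model, whose spins are monomers on Fisher graphs. The function in Theorem 2.2 is the critical spin correlator of [22, 9]. For ferromagnets, the convergence of critical spin correlations is due to Chelkak, Hongler and Izyurov [3] on the square lattice, and to Mahfouf [19] on doubly periodic graphs. The latter proof uses random-cluster techniques, which general dimer systems lack. Our phase boundary has the same form as the equation of Cimasoni and Duminil-Copin [4] for the critical temperature.

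The proof borrows several ideas. Moving one defect by one step at a time is the strategy of [7] and [10]. Reading the effect of the step from the second coefficient of a holomorphic spinor comes from [3]. That a flux can bind a null vector, with a topologically determined parity, is due to Kitaev [17]; see also [8]. The Grassmann representation of interacting dimers is that of [13]. What allows us to treat arbitrary graphs is a way of removing these null vectors, together with estimates that need no explicit discrete holomorphic functions.

## 1. A Pfaffian formula for tori with gaps

Let $G$ be a connected simple graph drawn in the plane with bounded faces, invariant under a lattice $\Lambda=\mathbb Ze_1\oplus\mathbb Ze_2$ of translations, and carrying positive periodic edge weights. We assume that a set $V_0$ of representatives of the vertices modulo $\Lambda$ is finite and of even size. Put $G_n=G/n\Lambda$, and let $\operatorname M(H)$ be the total weight of the perfect matchings of a graph $H$.

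Fix a periodic Kasteleyn orientation, so that each face has an odd number of clockwise edges. Let $K$ be the weighted antisymmetric adjacency matrix. With $f_x=(f(v+x))_{v\in V_0}$, write $(Kf)_x=\sum_{y\in\Lambda}\mathsf k_yf_{x+y}$. The *characteristic polynomial* is
$$P(\theta)=\det\hat K(\theta),\qquad \hat K(\theta)=\sum_y\mathsf k_ye^{i\theta\cdot y},\qquad\theta\in(\mathbb R/2\pi\mathbb Z)^2 .$$
It is real and even.

For $\theta\in\Theta=\{0,\pi\}^2$, let $K_n^\theta$ be the matrix by which $K$ acts on functions satisfying $f(v+ne_j)=e^{i\theta_j}f(v)$. It is obtained from the matrix of $G_n$ by reversing the edges across at most two seams. We use the classical formula [15, 21, 5]
$$\operatorname M(G_n)=\frac12\sum_{\theta\in\Theta}\sigma_\theta\operatorname{Pf}K_n^\theta,\qquad\sigma_\theta=\pm1,\quad\prod_\theta\sigma_\theta=-1. \tag{1.1}$$
Each matching is counted negatively by exactly one of the four terms. This term is the same for two matchings exactly when their symmetric difference is null-homologous mod 2. The formula holds for every Kasteleyn-oriented graph cellularly embedded in the torus. Up to a common sign, the $\sigma_\theta$ depend only on the orientation near two cycles generating the homology, as one reads off from their expression by Arf invariants [5].

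Let $\mu_1\ge\mu_2\ge\mu_3\ge\mu_4$ be the total weights of the four classes of perfect matchings of $G_1$, and let $\mu$ be their sum. Then
$$\prod_{\theta\in\Theta}\operatorname{Pf}\hat K(\theta)=-\prod_{i=1}^4(\mu-2\mu_i).\tag{1.2}$$

For a finite set $\gamma$ of edges, a superscript $\gamma$ on a matrix means that these edges are reversed. Let $\partial\gamma$ be the mod 2 boundary of the dual edges; it is a sum of faces. Choose, periodically, a face $f(v)$ at each vertex $v$. We call $\gamma$ a *string for* a set $S$ of vertices if $\partial\gamma=\sum_{v\in S}f(v)$.

**Lemma 1.1.** *Let $S$ be a finite set of vertices of even size, and let $\gamma$ be a finite set of edges. Let $n$ be large, with the seams far from $S$ and $\gamma$. Then*
$$\frac12\sum_\theta\sigma_\theta\operatorname{Pf}\big((K_n^\theta)^\gamma|_{G_n\setminus S}\big)$$
*counts each perfect matching of $G_n\setminus S$ with its weight times $\pm1$. If $\gamma$ is a string for $S$, the sign is the same for all matchings.*

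*Proof.* Attach a pendant vertex to each $v\in S$, inside $f(v)$. This changes the number of clockwise edges of $f(v)$ by one, so reversing a string for $S$ restores the Kasteleyn condition. Apply (1.1) to the new graph. The two cycles that determine the $\sigma_\theta$ can be taken far from all changes, and the second statement follows. Reversing further edges only changes the signs of individual matchings. $\square$

We use Grassmann variables $\psi_v$, and write $\psi_S=\prod_{v\in S}\psi_v$ and $\mathcal Q(W)=-\frac12\sum W(u,v)\psi_u\psi_v$. For an antisymmetric matrix $R$, the expectation $\langle X\rangle_R$ of a polynomial $X$ is given by Wick's rule with $\langle\psi_u\psi_v\rangle_R=R(u,v)$. For a finite invertible $A$ we have $\langle X\rangle_{A^{-1}}=\int Xe^{\mathcal Q(A)}/\int e^{\mathcal Q(A)}$.

## 2. The correlation of gaps. Statement of the main results

A *gap* is a finite set of vertices. It is *even* or *odd* according to its size. For disjoint gaps whose union $S$ is even, define
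$$\omega(O_1,\dots,O_r)=\omega(S)=\lim_{n\to\infty}\frac{\operatorname M(G_n\setminus S)}{\operatorname M(G_n)}.\tag{2.1}$$
We consider the following two cases.

- **(N)** $P$ has no zero.
- **(C)** $P$ has exactly one zero, and its Hessian there is positive definite.

In case (C) we measure distances in the norm dual to this Hessian. In case (N) any Euclidean norm will do.

The correlation of a single even gap is given by (2.1). For an odd gap we put
$$\omega(O)^2=\lim_{x\to\infty}\omega(O,O+x)\ \text{ in case (N)},\qquad \omega(O)^2=\lim_{x\to\infty}|x|^{1/4}\omega(O,O+x)\ \text{ in case (C)},$$
with $\omega(O)\geq 0$. The existence of all these limits is part of the theorems.

Fix gaps $O_1,\dots,O_r$, of which an even number $m$ are odd. Let $x_1,\dots,x_r\in\Lambda$, and let $d=\min_{i\ne j}|x_i-x_j|$ tend to infinity.

**Theorem 2.1.** *In case (N) there is $c>0$ such that*
$$\omega(O_1+x_1,\dots,O_r+x_r)=\prod_{i=1}^r\omega(O_i)+O(e^{-cd}).\tag{2.2}$$
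*Moreover, exactly one of the following holds.*

*(a) (Deconfinement.) $\mu_1<\mu_2+\mu_3+\mu_4$, and $\omega(u)>0$ for some vertex $u$.*

*(b) (Confinement.) $\mu_1>\mu_2+\mu_3+\mu_4$, and $\omega(O)=0$ for every odd gap $O$.*

In case (C) the zero lies in $\Theta$, since $P$ is even. By (1.2), we are then on the boundary $\mu_1=\mu_2+\mu_3+\mu_4$.

**Theorem 2.2.** *In case (C), for every $\varepsilon>0$,*
$$\omega(O_1+x_1,\dots,O_r+x_r)=\Big(\prod_{i=1}^r\omega(O_i)+O(d^{-1+\varepsilon})\Big)\Big(2^{-m/2}\sum_q\prod_{i<j}|x_i-x_j|^{\frac12q_iq_j}\Big)^{1/2}.\tag{2.3}$$
*The sum is over all ways to assign charges $q_i=\pm1$ to the odd gaps and $q_i=0$ to the even gaps, with total charge zero. Moreover, $\omega(u)>0$ for some vertex $u$.*

Now let $J$ be a real periodic function on the nonempty finite sets of edges, supported on finitely many $\Lambda$-orbits. In the *interacting model*, the weight of each matching $M$ is multiplied by $\exp(\lambda\sum_{Y\subset M}J_Y)$.

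**Theorem 2.3.** *In case (N) there is $\lambda_0>0$ such that Theorem 2.1 holds for the interacting model whenever $|\lambda|<\lambda_0$, with the $\mu_i$ computed at $\lambda=0$. Every vertex with $\omega(u)>0$ at $\lambda=0$ keeps this property.*

Draw the triangular lattice as $\mathbb Z^2$ with the diagonals of slope 1. Give it weights invariant under $(2,0)$ and $(0,1)$: $a_0,a_1$ on horizontal edges, $b_0,b_1$ on vertical edges, and $c_0,c_1$ on diagonals. This is the family considered in [20].

**Corollary 2.4.** *For all positive weights, the $\mu_i$ are $a_0,a_1,c_0,c_1$. Case (C) holds if one of them equals the sum of the other three, and case (N) holds otherwise. On the unweighted triangular lattice there is $\omega_\triangle>0$ such that*
$$\omega(u_1,\dots,u_m)=\omega_\triangle^{\,m}+O(e^{-cd})$$
*for any even number of monomers at mutual distances at least $d$.*

The special case computed in [2] identifies the constant as $\omega_\triangle^2=0.1494\ldots$

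**Remark 1.** The errors are written additively because $\omega(O)$ can vanish for a particular gap, for instance one that isolates a vertex. No relation is assumed among the distances $|x_i-x_j|$.

**Remark 2.** A bipartite graph satisfying (N) always falls under (b), because two monomers of the same color have correlation zero. Thus Theorems 2.1 and 2.3 also prove confinement for such graphs.

## 3. Cores. Outline of proof

Below, $C$ and $c$ are positive constants. They may depend on $G$, on the gaps and on fixed exponents, but never on positions.

Let $K^{-1}$ be the matrix with Fourier transform $\hat K^{-1}$. In case (N) it decays exponentially. In case (C) we change the orientation so that the zero of $P$ is at $0$. The kernel $N$ of the real antisymmetric matrix $\hat K(0)$ has even dimension, and $P$ vanishes to order at least $\dim N$. Hence $\dim N=2$, and the adjugate of $\hat K$ vanishes at $0$. The derivatives of order $j$ of $\hat K^{-1}$ are therefore $O(|\theta|^{-1-j})$. A dyadic decomposition of the Fourier integral gives
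$$|\nabla^jK^{-1}(u,v)|\le C(1+|u-v|)^{-1-j},\tag{3.1}$$
where $\nabla$ denotes differences along $e_1$ and $e_2$.

**Lemma 3.1.** *The limit (2.1) exists, and for every finite $\gamma$,*
$$\big|\langle\psi_Se^{\mathcal Q(K^\gamma-K)}\rangle_{K^{-1}}\big|\le\omega(S).\tag{3.2}$$
*Equality holds if $\gamma$ is a string for $S$. The left side depends on $\gamma$ only through $\partial\gamma$.*

*Proof.* Put $X=\psi_Se^{\mathcal Q(K^\gamma-K)}$. Up to sign, the signed count in Lemma 1.1 is $\frac12\sum\sigma_\theta\int Xe^{\mathcal Q(K_n^\theta)}$. We show that its ratio to $\operatorname M(G_n)$ tends in absolute value to $|\langle X\rangle_{K^{-1}}|$. This gives all three claims, since changing $\gamma$ without changing $\partial\gamma$ multiplies all matchings by the same sign.

When $K_n^\theta$ is invertible, the entries of its inverse are Riemann sums converging to those of $K^{-1}$. Also $|\operatorname{Pf}K_n^\theta|\le\operatorname M(G_n)$. By (1.1), it only remains to show that in case (C) the term $\theta=0$ is $o(\operatorname M(G_n))$.

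The two normalized null vectors of $K_n^0$ have entries $O(1/n)$, and the inverse on their orthogonal complement has bounded entries. So this term is $O(n^{-2}\Pi^{1/2})$, where $\Pi$ is the product of the $P(\vartheta)$ over $n\vartheta\equiv0$, $\vartheta\ne0$.

We compare $\Pi$ with $\det K_n^{(\pi,0)}$. Fix $\vartheta_2=2\pi l/n$ with $|l|\le n/2$, and factor $P$ as a Laurent polynomial in $e^{i\vartheta_1}$. Each root $\zeta$ contributes $|1-\zeta^n|/|1+\zeta^n|$ to the ratio. Since $P\asymp|\vartheta|^2$, the roots satisfy $|\log|\zeta||\ge c|\vartheta_2|$. Thus a row $l\ne0$ contributes at most $1+Ce^{-c|l|}$. For $l=0$, the double root at $1$ contributes $n^2/4$, and the other roots are off the unit circle. Hence $\Pi\le Cn^2\operatorname M(G_n)^2$, and the term is $O(\operatorname M(G_n)/n)$. $\square$

A string joining two odd gaps is long, and $K^\gamma$ may be nearly singular because of null vectors sitting at its ends. We first remove these null vectors.

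Fix a face $f_0$ containing the origin. Let $K^\flat$ be $K$ with the edges reversed along a dual path from $f_0$ to infinity. We show in Sections 4 and 5 that the kernel $\mathcal N$ of $K^\flat$ in $\ell^2$ has finite dimension. Choose a set $U$ of vertices such that restriction $\mathcal N\to\mathbb R^U$ is bijective. Attach a new pendant vertex $u^*$ to each $u\in U$ by an edge of weight 1. We call this modification a *core*, and denote the resulting matrix by $A_\circ$.

**Lemma 3.2.** *$A_\circ$ has no nonzero null vector in $\ell^2$.*

*Proof.* Let $f$ be a null vector in $\ell^2$. The equations at the vertices $u^*$ give $f|_U=0$. The other equations say that $K^\flat f$ is supported on $U$, with values $\pm f(u^*)$. But $K^\flat f$ is orthogonal to $\mathcal N$, so these values vanish. Hence $f\in\mathcal N$ and $f|_U=0$, and so $f=0$. $\square$

Let $\mathbf a=(a_1,\dots,a_m)\in\Lambda^m$, with $m$ even and mutual distances at least $d$. Choose $\gamma$ with $\partial\gamma=\sum_j(f_0+a_j)$, and put $S=\bigcup_j(U+a_j)$. Let $A_{\mathbf a}$ be $K^\gamma$ with pendant vertices attached to $S$. Define $Z(\mathbf a)$ to be the left side of (3.2). It is symmetric in the $a_j$ and translation invariant.

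A *gauge transformation* changes the signs of some rows and of the corresponding columns. Two sign patterns with the same product around every cycle are gauge equivalent. So $A_{\mathbf a}$ is gauge equivalent to a translate of $A_\circ$ on a disk containing one core, and to $K$ on a disk containing none. We use these local gauges without further mention.

We need some standard facts about Gaussian Grassmann integrals. Let $R$ be an antisymmetric inverse of $A$, and let $W$ be antisymmetric with finitely many nonzero entries. Then
$$\langle e^{\mathcal Q(W)}\rangle_R^2=\det(1+RW).\tag{3.3}$$
If this vanishes, $A+W$ annihilates a nonzero finite combination of columns of $R$. Otherwise $R'=(1+RW)^{-1}R$ is an antisymmetric inverse of $A+W$, its columns are such combinations, and
$$\langle Xe^{\mathcal Q(W)}\rangle_R=\langle e^{\mathcal Q(W)}\rangle_R\,\langle X\rangle_{R'}.\tag{3.4}$$

Let $K_*$ be the direct sum of $K$ and a matrix of Pfaffian 1 indexed by the pendant vertices. Integrating out the pendant variables gives $Z(\mathbf a)=|\langle e^{\mathcal Q(A_{\mathbf a}-K_*)}\rangle_{K_*^{-1}}|$. So if $Z(\mathbf a)\ne0$, then $A_{\mathbf a}$ has an inverse $R$ of the above kind. We draw two consequences from (3.4).

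First, an *elementary move* replaces one $a_j$ by $a_j+e$, where $e\in\{\pm e_1,\pm e_2\}$. It reverses the edges on a fixed dual path from $f_0+a_j$ to $f_0+a_j+e$, and reattaches the pendant vertices. In the local gauge it adds a fixed finite matrix $W_e$. Thus the new configuration $\mathbf a'$ satisfies
$$Z(\mathbf a')=Z(\mathbf a)\,\big|\langle e^{\mathcal Q(W_e)}\rangle_R\big|.\tag{3.5}$$

Second, for each gap $O$ fix $\gamma_O$ with $\partial\gamma_O=\sum_{v\in O}f(v)+|O|f_0$, and put
$$X_O=\psi_O\,e^{\mathcal Q(K^{\gamma_O}-K)}\quad(O\text{ even}),\qquad X_O=\psi_O\psi_{U^*}\,e^{\mathcal Q(A_\circ^{\gamma_O}-A_\circ)}\quad(O\text{ odd}).$$
Here $U^*$ is the set of pendant vertices; the factor $\psi_{U^*}$ disables the pendant edges. Let $\mathbf a$ list the $x_i$ belonging to odd gaps, and let $X_i$ be $X_{O_i}$ translated by $x_i$. Lemma 3.1 gives
$$\omega(O_1+x_1,\dots,O_r+x_r)=Z(\mathbf a)\,|\langle X_1\cdots X_r\rangle_R|.\tag{3.6}$$

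**Lemma 3.3.** *Let $\Xi(\mathbf a)$ be a symmetric function that changes by at most $\delta(d)$ in an elementary move, where $\delta$ is decreasing and summable. Then there is a constant $\Xi_m$ such that $|\Xi(\mathbf a)-\Xi_m|\le C\sum_{t\ge cd}\delta(t)$ for large $d$.*

*Proof.* Choose a unit vector $\nu$ such that $|\nu\cdot(a_i-a_j)|\ge c|a_i-a_j|$ for all $i\neq j$, with $c$ depending only on $m$. Number the points so that $\nu\cdot a_j$ increases. Follow $a_j+tj\nu$, $t\ge0$, by elementary moves. This takes boundedly many moves per unit of time, and the mutual distances are at least $cd+t-C$. So $\Xi$ converges along the path, with the stated error.

For large $t$, the configurations on two such paths can be joined, by rotating $\nu$, in $O(t)$ moves that keep the distances above $ct$. Since $t\delta(ct)\to0$, the limit does not depend on the path. $\square$

*Outline of proof.* By (3.5) and (3.6), everything depends on the entries of $R$ near the gaps. In case (N) they are determined locally, and the parity of $|U|$ decides between confinement and deconfinement (Section 4). In case (C) we construct special solutions for one core (Section 5), and glue them to explicit spinors to evaluate an elementary move (Section 6). Section 7 sums the moves and identifies the constants. Section 8 adds the interaction.

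## 4. Locality

In this section we assume (N). We also allow cores on the tori $G_n$, with arbitrary seams.

**Lemma 4.1.** *The space $\mathcal N$ has finite dimension, and $A_\circ$ has a bounded inverse $R_\circ$. For $d$ and $n$ large, all matrices with cores have uniformly bounded inverses $R$, and $|R(u,v)|\le Ce^{-c|u-v|}$. These bounds do not depend on the number of cores.*

*Proof.* Take functions $\chi_i$ with $\sum\chi_i^2=1$ that are $C/L$-Lipschitz and supported in disks of radius $L$ with bounded overlap. For each of our matrices $A$,
$$\sum_i\|A\chi_if\|^2\le2\|Af\|^2+CL^{-2}\|f\|^2 .\tag{4.1}$$
Since $K$ has a bounded inverse, taking $L$ large shows that $\|K^\flat f\|\ge c\|f\|$ whenever $f$ vanishes on a large fixed disk. So $K^\flat$ and $A_\circ$ have finite dimensional kernels and closed ranges. Being antisymmetric and injective, $A_\circ$ is invertible.

For large $d$, each disk meets at most one core. Then (4.1) bounds $A$ from below uniformly. Finally, conjugation by $e^{c|\cdot-v|}$ changes $A$ by $O(c)$ in norm, and this gives the decay (the Combes–Thomas argument). $\square$

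In particular $Z(\mathbf a)\ne0$ for large $d$.

Suppose that $A$ and $A'$ are two such matrices, or direct sums of them, and that they agree on a finite set $D$ of vertices. Let $\delta(u)$ be the distance from $u$ to the vertices outside $D$. We have $R1_D-1_DR'=R(1_DA'-A1_D)R'$, and the middle factor is supported at the boundary of $D$. Hence
$$\sum_v|R(u,v)-R'(u,v)|\le Ce^{-c\delta(u)}.\tag{4.2}$$

Let $X_1,\dots,X_r$ be fixed polynomials placed at centers with mutual distances at least $d$, and suppose that every core is at a center. Take for $D$ the union of the disks of radius $d/3$ about the centers. Take for $A'$ a direct sum of copies of $A_\circ$ and $K$. Then (4.2) gives
$$\langle X_1\cdots X_r\rangle_R=\prod_i\langle X_i\rangle_{R_i}+O(e^{-cd}),\tag{4.3}$$
where $R_i=R_\circ$ at a core and $R_i=K^{-1}$ elsewhere.

**Lemma 4.2 (Elementary move).** $Z(\mathbf a')/Z(\mathbf a)=1+O(e^{-cd})$.

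*Proof.* By (3.5) and (4.3), the ratio is $c_e+O(e^{-cd})$, where $c_e=|\langle e^{\mathcal Q(W_e)}\rangle_{R_\circ}|$. Moving two distant cores by $e$, one after the other, leaves $Z$ unchanged. So $c_e^2=1$. $\square$

**Proposition 4.3.** *$|U|$ is odd if and only if $\mu_1<\mu_2+\mu_3+\mu_4$.*

*Proof.* We carry one core around the torus. Fix $L$ large, and let $n\gg L$ be odd. On $G_n$, place cores at $0$ and $Le_2$, joined by a fixed dual path. Move the first core $n$ times by $e_1$. This gives matrices $A_0,\dots,A_n$, and the edges reversed by the moves form a seam $\gamma_1$.

Let $\gamma_2$ be a seam in the direction $e_2$, at distance of order $n$ from the origin. Define $s=\pm1$ on the vertices of $G$ to be $1$ near the origin and to change sign across each lift of $\gamma_2$. Thus $s(v+ne_1)=-s(v)$. Obtain $A_t'$ from $A_t$ by reversing $\gamma_2$ and multiplying the pendant edge at each $u+te_1$, $u\in U$, by $s(u+te_1)$.

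Near $te_1$, the gauge transformation $s$ carries the pair $(A_t,A_{t+1})$ to $(A'_t,A'_{t+1})$. By (4.2), the ratios $\operatorname{Pf}A_{t+1}/\operatorname{Pf}A_t$ and $\operatorname{Pf}A'_{t+1}/\operatorname{Pf}A'_t$ differ by $O(e^{-cL})$. Their moduli are close to $c_{e_1}=1$, so they have the same sign. Therefore
$$\operatorname{Pf}A_0\operatorname{Pf}A_n\operatorname{Pf}A_0'\operatorname{Pf}A_n'>0 .\tag{4.4}$$

Write $p(\gamma)=\operatorname{Pf}(K_n^0)^\gamma$. The matrices $A_0$ and $A_0'$ come from $K_n^0$ and $(K_n^0)^{\gamma_2}$ by the same finite modification near the origin. So $\operatorname{Pf}A_0/p(\emptyset)$ and $\operatorname{Pf}A_0'/p(\gamma_2)$ have the same limit $\pm Z(0,Le_2)\neq0$ as $n\to\infty$. In the same way, $\operatorname{Pf}A_n/p(\gamma_1)$ and $(-1)^{|U|}\operatorname{Pf}A_n'/p(\gamma_1+\gamma_2)$ have the same sign for large $n$. The factor $(-1)^{|U|}$ appears because the pendant edges of the first core are negated in $A'_n$.

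By (4.4), the product of the four values of $p$ has sign $(-1)^{|U|}$. This product does not depend on where the seams are drawn, since each gauge transformation enters it twice. So it equals $\prod_\theta\operatorname{Pf}K_n^\theta$.

Pass to a real Fourier basis. The change of basis has determinant 1, because $|V_0|$ is even. As $n$ is odd, $K_n^\theta$ splits into $\hat K(\theta)$ and $(n^2-1)/2$ blocks that are real forms of matrices $\hat K(\vartheta)$. The Pfaffian of such a block is continuous and nonzero in $\vartheta$, so its sign is constant. Hence $\prod_\theta\operatorname{Pf}\hat K(\theta)$ has sign $(-1)^{|U|}$. Now use (1.2), in which only the factor $\mu-2\mu_1$ can be negative. $\square$

## 5. A single core at criticality

In this section and the next we assume (C), and we fix $0<\eta<1/4$. We write $(f,g)=\sum_vf(v)g(v)$. A function on the plane is evaluated at a vertex $v+x$, $v\in V_0$, by taking its value at $x$. For a linear function $l$, let $B_l=\sum_yl(y)\mathsf k_y$; this is a symmetric matrix.

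**Lemma 5.1.** *There are a linear complex coordinate $z$, with $|z|$ the norm of Section 2, periodic complex functions $\phi,\phi_1$, and a constant $b\ne0$, such that $\operatorname{Re}\phi$ and $\operatorname{Im}\phi$ span $N$ and*
$$\bar\phi^TB_l\phi=0,\qquad\phi^TB_l\phi=b\,\bar\partial l,\qquad K(z\phi+\phi_1)=0.\tag{5.1}$$

*Proof.* By a Schur complement, the quadratic part of $P$ is a positive multiple of $-\det(B_l|_N)$, where $l(y)=\theta\cdot y$. So the forms $B_l|_N$ fill a plane on which the determinant is negative definite. The orthogonal complement of this plane, with respect to the determinant, is spanned by a definite form. Hence all $B_l|_N$ are traceless in a suitable basis $\phi',\phi''$ of $N$.

Put $\phi=\phi'+i\phi''$. Then $\bar\phi^TB_l\phi=0$, and $|\phi^TB_l\phi|^2$ is proportional to the Hessian. This yields $z$ and $b$. Finally, $K(z\phi)=B_z\phi$ is periodic, and it is orthogonal to $N$ by the first two identities. So it lies in the range of $\hat K(0)$. $\square$

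Let $A$ be $K^\flat$, $A_\circ$ or $A_{\mathbf a}$. Let $\rho$ be one plus the distance to the nearest of the points $a_j$; for $K^\flat$ and $A_\circ$ the only such point is $0$. Put
$$\|f\|_p=\sup\rho^p|f|,\qquad[f]_p=\|Af\|_{p+1}+\|f\|_{p-1}.$$
Away from the cores, we regard functions on the vertices as odd functions on the double cover branched at the $a_j$. There $A$ acts as $K$. A *spinor* is an odd complex function on the corresponding double cover of the plane.

For a holomorphic spinor $F$, let $\mathcal LF=\operatorname{Re}(\phi F+\phi_1F')$ outside a fixed neighborhood of the cores, and let $\mathcal LF=0$ inside it. By (5.1) and Taylor's formula, away from the cores,
$$|A\mathcal LF(v)|\le C\max|F''|,\tag{5.2}$$
the maximum being over a bounded neighborhood of $v$.

We also need an interior estimate. Let $D$ be a disk of radius $t$ about $v$ that avoids the cores, and let $\chi$ be a smooth cutoff for $D$. From $\chi f=K^{-1}(\chi Kf+[K,\chi]f)$ and (3.1),
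$$|\nabla^jf(v)|\le C\Big(s_j\max_D|Af|+t^{-2-j}\sum_D|f|\Big),\qquad s_0=t,\quad s_1=\log t,\quad s_2=1.\tag{5.3}$$

**Lemma 5.2.** *If $f$ is real and $[f]_p<\infty$, there is a locally Lipschitz spinor $F$, vanishing near the $a_j$ and bounded by a constant times the local maximum of $|f|$, such that*
$$|\bar\partial F|\le C[f]_p\,\rho^{-p-1},\qquad|f-\operatorname{Re}\phi F|\le C[f]_p\,\rho^{-p}.$$

*Proof.* Away from the cores write $f_x=\operatorname{Re}(F_x\phi)+f_x^\perp$, with $f_x^\perp\perp N$. If $x_1,x_2$ denote the lattice coordinates, then
$$(Kf)_x=\hat K(0)f^\perp_x+\sum_iB_{x_i}\nabla_if_x+O(|\nabla^2f|).$$
Here and below the error terms are local maxima. Since $\hat K(0)$ is invertible on $N^\perp$, we get $f^\perp=O(|Kf|+|\nabla f|)$. Differencing gives $\nabla f^\perp=O(|Kf|+|\nabla^2f|)$. Now multiply the display by $\phi^T$ and use (5.1), to obtain
$$\sum_i(\bar\partial x_i)\nabla_iF_x=O(|Kf|+|\nabla^2f|).$$
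The same bound holds for $\bar\partial F$ when $F$ is the piecewise affine interpolation of the $F_x$. Apply (5.3) with $t\asymp\rho$, and cut $F$ off near the cores. $\square$

**Lemma 5.3.** *(a) Let $0<p<1/2$. If $\|f\|_p<\infty$, then $\|f\|_p\le C[f]_p$, with $C$ independent of $\mathbf a$.*

*(b) Let $A$ be $K^\flat$ or $A_\circ$, and let $1/2<p<3/2$. If $[f]_p<\infty$, there is $\operatorname{co}(f)\in\mathbb C$ such that*
$$f=\mathcal L(\operatorname{co}(f)z^{-1/2})+O(\rho^{-p}).$$
*If $\operatorname{co}(f)=0$, then $\|f\|_p\le C[f]_p$.*

*Proof.* For $1<s<2$, the Cauchy transform of a function bounded by $\rho^{-s}$ is $O(\rho^{1-s})$. This is uniform in $\mathbf a$, since $\rho^{-s}\le\sum_j(1+|z-a_j|)^{-s}$. Take $F$ from Lemma 5.2.

(a) The function $F^2$ is single valued and tends to zero at infinity. So it is the Cauchy transform of $2F\bar\partial F$. With $s=2p+1$ we get $\|F\|_p^2\le C\|F\|_p[f]_p$. The claim follows from Lemma 5.2.

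(b) The function $z^{1/2}F$ is single valued and $o(|z|)$. So it differs by a constant, which we call $\operatorname{co}(f)$, from the Cauchy transform of $z^{1/2}\bar\partial F$. Take $s=p+1/2$. $\square$

Suppose that $f$ is bounded and $Af$ has finite support. Then (b) applies with $p=1$, and after that with $p=3/2-\eta$. Such an $f$ lies in $\ell^2$ exactly when $\operatorname{co}(f)=0$. In particular $\|f\|_1\le C\|f\|_0$ on $\mathcal N$. So the unit ball of $\mathcal N$ is compact, and $\mathcal N$ has finite dimension.

For two such functions $f$ and $g$ we have Green's formula
$$(f,Ag)+(Af,g)=\frac{\pi}{2\operatorname{covol}\Lambda}\operatorname{Re}\big(b\operatorname{co}(f)\operatorname{co}(g)\big).\tag{5.4}$$
To see this, let $\chi$ be a smooth cutoff at a large scale. The left side equals $\sum_{u,v}f(u)A(u,v)(\chi(u)-\chi(v))g(v)$. By (5.1), as the scale grows this tends to
$$-\frac1{2\operatorname{covol}\Lambda}\operatorname{Re}\int b\operatorname{co}(f)\operatorname{co}(g)\,\frac{\bar\partial\chi}{z},$$
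and $\int\bar\partial\chi/z=-\pi$.

**Lemma 5.4.** *Let $p\in(0,\frac12)\cup(\frac12,\frac32)$, and suppose that $A_\circ$ has no nonzero null vector with $\|f\|_p<\infty$. If $h=O(\rho^{-s})$ with $p+s>2$, then $A_\circ g=h$ has a solution $g=O(\rho^{p-1})$.*

*Proof.* We claim that $\|f\|_p\le C\|A_\circ f\|_{p+1}$ for finitely supported $f$. Otherwise there are $f_n$ with $\|f_n\|_p=1$ and $\|A_\circ f_n\|_{p+1}\to0$. Every pointwise limit point of this sequence is a null vector, hence zero. So $\|f_n\|_{p-1}\to0$, contradicting Lemma 5.3.

The functional $A_\circ f\mapsto-(f,h)$ is therefore bounded for $\|\cdot\|_{p+1}$. By the Hahn–Banach theorem it is represented by some $g$ with $\sum\rho^{-p-1}|g|<\infty$. Then $A_\circ g=h$, and (5.3) gives the pointwise bound. $\square$

**Proposition 5.5.** *After multiplying $\phi$ and $\phi_1$ by a constant, the following hold.*

*(a) The bounded real null vectors of $A_\circ$ are the multiples of a function $\Phi=\mathcal L(z^{-1/2})+O(\rho^{-3/2+\eta})$.*

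*(b) There are an antisymmetric $R_\circ$ with $A_\circ R_\circ=1$ and a real $\kappa\ne0$ such that, for each $v$,*
$$R_\circ(\cdot,v)=\beta(v)\mathcal L(iz^{-1/2})+O(\rho^{-3/2+\eta}),\qquad\beta=\Phi/\kappa.$$

*(c) There are null vectors $\Psi_w=\mathcal L(wz^{1/2})+g_w$, real linear in $w\in\mathbb C$, with $g_w=O(|w|\rho^{-1/2+\eta})$ and $\nabla g_w=O(|w|\rho^{-3/2+\eta})$.*

*Proof.* (a) By Lemma 3.2, the map $\operatorname{co}$ is injective on bounded null vectors. By (5.4), the form $\operatorname{Re}(bw^2)$ vanishes on its image. So these vectors form a space of dimension at most 1.

Suppose the dimension were 0. Apply Lemma 5.4 with $p=1/4$ and $h=A_\circ\mathcal L(z^{-1/2})=O(\rho^{-5/2})$. Then $\mathcal L(z^{-1/2})-g$ is a nonzero bounded null vector, a contradiction.

So the dimension is 1, and we rescale $\phi$ to make $\operatorname{co}(\Phi)=1$. Then $b$ is imaginary, and the right side of (5.4) becomes $\kappa\operatorname{Im}(\operatorname{co}(f)\operatorname{co}(g))$.

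(b) By (a), Lemma 5.4 applies with $p=1/2+\eta$. It gives a bounded solution of $A_\circ g=\delta_v$. Subtract a multiple of $\Phi$ to make $\operatorname{co}(g)$ imaginary, and call the result $R_\circ(\cdot,v)$. Formula (5.4) for $\Phi$ and a column gives $\beta=\Phi/\kappa$. For two columns it gives the antisymmetry.

(c) Apply Lemma 5.4 with $p=1/2+\eta$ and $h=-A_\circ\mathcal L(wz^{1/2})=O(\rho^{-3/2})$, for $w=1$ and $w=i$. The bound on $\nabla g_w$ follows from (5.3). $\square$

## 6. Elementary move at criticality

For $q\in\{\pm1\}^m$ with sum zero, put
$$E_q=\prod_{j<k}|a_j-a_k|^{\frac12q_jq_k},\qquad\Sigma=\sum_qE_q,\qquad\mathcal E(\mathbf a)=(2^{-m/2}\Sigma)^{1/2}.$$
Define the spinors
$$F_j(z)=\frac{2i}{\Sigma}\,(z-a_j)^{-1/2}\sum_{q:\,q_j=1}E_q\prod_{k\ne j}\Big(\sqrt{\frac{z-a_k}{a_j-a_k}}\,\Big)^{q_k},$$
where the roots under the product equal 1 at $z=a_j$. Each $F_j$ is $O(1/z)$ at infinity.

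**Lemma 6.1.** *For $\zeta=z-a_k$ with $|\zeta|\le d/3$,*
$$F_j=\zeta^{-1/2}\big(i\delta_{jk}+\Gamma_{jk}+w_{jk}\zeta+O(d^{-2}|\zeta|^2)\big),\qquad w_{jk}=O(1/d).$$
*The matrix $\Gamma$ is real, antisymmetric and orthogonal, and $w_{jj}=2i\,\partial_{a_j}\log\Sigma$. Moreover $|F_j|^2\le2/\min_k|z-a_k|$.*

*Proof.* The first two coefficients at $a_j$ are read off from the formula, using $E_q=E_{-q}$.

At $a_k\ne a_j$, only the terms with $q_k=-1$ contribute to the leading coefficient. They share the factor $i\sqrt{(a_j-a_k)/(a_k-a_j)}=\pm1$. Up to a common real factor, each of them equals $E'_q\prod_{l\ne j,k}\xi_l^{q_l}$. Here $E_q'$ is the Coulomb product of the remaining points, and $\xi_l$ is the phase of $\sqrt{(a_k-a_l)/(a_j-a_l)}$. Negating the remaining charges conjugates this term. So $\Gamma_{jk}$ is real.

The function $F_jF_l$ is rational, has at most simple poles, and is $O(z^{-2})$ at infinity. Its residues therefore sum to zero:
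$$\sum_k(i\delta_{jk}+\Gamma_{jk})(i\delta_{lk}+\Gamma_{lk})=0.$$
This says that $\Gamma$ is antisymmetric and orthogonal. The moduli of the residues of $F_j^2$ thus sum to 2, which bounds $F_j$. The remaining bounds are Cauchy estimates. $\square$

Put $p=1/2-\eta$, and let $\mathcal C_j$ be the set of vertices within a fixed large distance of $a_j$. We take this distance so large that $\mathcal C_j$ contains the supports of $W_e$ and of the relevant $X_O$, as well as a vertex where $\Phi\ne0$. We also take it so large that Lemma 5.3(a) gives, for $\|f\|_p<\infty$,
$$\|f\|_p\le C\big(\|Af\|_{p+1}+\max_{\bigcup\mathcal C_j}|f|\big).\tag{6.1}$$
Here and below $A=A_{\mathbf a}$.

**Proposition 6.2.** *For large $d$ we have $Z(\mathbf a)\ne0$. For $u,v\in\mathcal C_j$, with $\Psi=\Psi_{w_{jj}}$,*
$$R(u,v)=R_\circ(u,v)+\Psi(u)\beta(v)-\beta(u)\Psi(v)+O(d^{-2+3\eta}).\tag{6.2}$$
*For $u\in\mathcal C_k$ and $v\in\mathcal C_j$ with $k\ne j$,*
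$$R(u,v)=\Gamma_{jk}\Phi(u)\beta(v)+O(d^{-1+\eta}).\tag{6.3}$$
*If $v$ is at distance $L\ge d/2$ from the nearest core, and $\chi$ is a cutoff for the disk of radius $L/2$ about $v$, then for all $u$,*
$$|R(u,v)-\chi(u)K^{-1}(u,v)|\le Cd^{-1/2}\rho(u)^{-p}.\tag{6.4}$$

*Proof.* Let $\chi_k$ be a smooth cutoff, equal to 1 within $d/8$ of $a_k$ and to 0 beyond $d/4$. Using the local coordinate $\zeta$ and the local gauge at each core, define
$$H_j=\mathcal LF_j+\sum_k\chi_k\Big(\Gamma_{jk}\Phi+\Psi_{w_{jk}}-\mathcal L(\Gamma_{jk}\zeta^{-1/2}+w_{jk}\zeta^{1/2})\Big).$$
For $v\in\mathcal C_j$, our approximation to $R(\cdot,v)$ is
$$g_v=\beta(v)H_j+\chi_j\Big(R_\circ(\cdot,v)-\beta(v)\mathcal L(i\zeta^{-1/2})\Big).$$
By Proposition 5.5, the terms multiplied by cutoffs are $O(\rho^{-3/2+\eta})$. Hence $|g_v|\le C\rho^{-1/2}$.

We estimate $h_v=Ag_v-\delta_v$ using (5.2). Where $\chi_k=1$, the function $g_v$ is an exact solution plus $\beta(v)\mathcal L$ applied to a holomorphic remainder of size $O(d^{-2}|\zeta|^{3/2})$. There $h_v=O(d^{-2}\rho^{-1/2})$. Where a cutoff varies, $h_v=O(d^{-5/2+\eta})$. Elsewhere $h_v=O(\rho^{-5/2})$. Thus $|h_v|\le Cd^\eta\rho^{-1/2}(d+\rho)^{-2}$, and so
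$$\|h_v\|_{p+1}\le Cd^{-1},\qquad\sum\rho^{-s}|h_v|\le Cd^{\eta-1/2-s}\quad(0\le s<3/2).\tag{6.5}$$

Let $f$ be $O(1/|z|)$ at infinity, with $\sum\rho^{-1/2}|Af|<\infty$. Since $g_u$ is also $O(1/|z|)$, summation by parts has no boundary term. For $u\in\bigcup\mathcal C_j$ it gives
$$f(u)=-(g_u,Af)-(h_u,f).\tag{6.6}$$
The last term is at most $Cd^{-1+2\eta}\|f\|_p$ in absolute value. For large $d$ it can be absorbed in (6.1), and we obtain
$$\|f\|_p\le C\Big(\|Af\|_{p+1}+\sum\rho^{-1/2}|Af|\Big).\tag{6.7}$$
In particular, $A$ annihilates no nonzero finite combination of columns of $K_*^{-1}$. So $Z(\mathbf a)\ne0$.

Now take $f=R(\cdot,v)-g_v$, for which $Af=-h_v$. By (6.5) and (6.7), $\|f\|_p\le Cd^{-1+\eta}$. This proves (6.3).

For $u,v\in\mathcal C_j$, (6.6) gives $f(u)=(g_u,h_v)+O(d^{-2+3\eta})$. Also $g_u=\beta(u)H_j+O(\rho^{-3/2+\eta})$. Using (6.5) with $s=3/2-\eta$, and writing $\nu(v)=(H_j,h_v)$, we find
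$$R(u,v)=R_\circ(u,v)+\Psi(u)\beta(v)+\beta(u)\nu(v)+O(d^{-2+3\eta}).$$
Both $R$ and $R_\circ$ are antisymmetric. Hence
$$\beta(v)(\Psi+\nu)(u)+\beta(u)(\Psi+\nu)(v)=O(d^{-2+3\eta}).$$
Take first $u=v=u_0$, where $\beta(u_0)\ne0$, and then $v=u_0$ with $u$ arbitrary. This gives $\nu=-\Psi+O(d^{-2+3\eta})$, proving (6.2).

Finally, for $v$ as in (6.4), let $f=R(\cdot,v)-\chi K^{-1}(\cdot,v)$. Then $Af$ is $O(L^{-2})$ and is supported on $O(L^2)$ vertices, where $\rho\asymp L$. So (6.7) gives (6.4). $\square$

**Lemma 6.3 (Elementary move).** *In an elementary move, $\log(Z/\mathcal E)$ changes by $O(d^{-2+3\eta})$.*

*Proof.* Move $a_j$ by $e$, and write $W=W_e$. By (3.3) and (3.5), $Z(\mathbf a')^2/Z(\mathbf a)^2=\det(1+RW)$. By (6.2), this tends to $\det(1+R_\circ W)\geq 0$ as $d\to\infty$. The limit equals 1, by the translation argument of Lemma 4.2.

Let $T=W(1+R_\circ W)^{-1}$, which is antisymmetric and has finite support. Since $\Psi=O(1/d)$ on $\mathcal C_j$, expanding the determinant by (6.2) gives
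$$\log\frac{Z(\mathbf a')^2}{Z(\mathbf a)^2}=2(\beta,T\Psi)+O(d^{-2+3\eta}).\tag{6.8}$$

We evaluate $(\beta,T\Psi)$ using translation invariance. The function $\Psi'=\Psi-R_\circ T\Psi$ satisfies $W\Psi'=T\Psi$, so it is a null vector of $A_\circ+W$. By Proposition 5.5(b), the leading coefficient of $\Psi'-\Psi$ is $-i(\beta,T\Psi)$.

On the other hand, $A_\circ+W=\tau A_\circ\tau^{-1}$, where $\tau$ is translation by $e$ followed by a gauge transformation. We choose its sign so that, far away, $\tau$ moves the points of the double cover by a bounded distance. Then $\tau\Psi$ is another null vector of $A_\circ+W$. Expanding $(z-e)^{1/2}$ and using Proposition 5.5(c), we see that $\tau\Psi-\Psi$ has leading coefficient $-\frac12ew_{jj}$.

The difference $\Psi'-\tau\Psi$ is a bounded null vector, hence a real multiple of $\tau\Phi$. Its leading coefficient is therefore real. Comparing imaginary parts gives
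$$2(\beta,T\Psi)=\operatorname{Im}(ew_{jj})=2\operatorname{Re}(e\,\partial_{a_j}\log\Sigma).$$
This is the derivative of $\log\Sigma$ when $a_j$ moves in the direction $e$. The second derivatives of $\log\Sigma$ are $O(d^{-2})$. So it equals the increment of $\log\mathcal E^2$ up to $O(d^{-2})$, and the lemma follows from (6.8). $\square$

## 7. The proof of Theorems 2.1 and 2.2

In case (N), put $\mathcal E=1$ and $\delta=e^{-cd}$. In case (C), put $\delta=d^{-1+3\eta}$.

**Step 1.** *The correlation of cores.* By Lemmas 3.3, 4.2 and 6.3, there are constants $C_m>0$ such that
$$Z(\mathbf a)=C_m\,\mathcal E(\mathbf a)\,(1+O(\delta)),\tag{7.1}$$
uniformly in $\mathbf a$.

Let $\mathbf a$ consist of $m/2$ translates of the pair $(0,x)$, and send them to infinity at comparable mutual distances. Since $K^{-1}$ decays, Wick's rule gives $Z(\mathbf a)\to Z(0,x)^{m/2}$. Also $\mathcal E(\mathbf a)\to\mathcal E(0,x)^{m/2}$, because only the charge assignments that make every pair neutral survive. Now let $x\to\infty$ in (7.1). We obtain $C_m=C_2^{m/2}$.

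**Step 2.** *General gaps.* We claim that
$$|\langle X_1\cdots X_r\rangle_R|=\prod_i\alpha_i+O(\delta),\tag{7.2}$$
where $\alpha_i$ depends only on $X_i$, and $\alpha_i=\omega(O_i)$ for an even gap. In case (N) this is (4.3), with $\alpha_i=|\langle X_i\rangle_{R_\circ}|$ at a core.

In case (C), use Proposition 6.2 in Wick's rule. A contraction between an even gap and a core is $O(d^{-1/2})$. A contraction between two different even gaps is $O(d^{-1+\eta})$. The polynomial at an even gap is even, so it has an even number of contractions leading elsewhere. Hence, with an error $O(\delta)$, the even gaps decouple and contribute the factors $\omega(O_i)$.

With the same error, the variables in $\mathcal C_j$ may be replaced by $\psi_u^{(j)}+\Phi(u)\xi_j$. Here the families $\psi^{(j)}$ are independent with covariance $R_\circ$, and the $\xi_j$ are independent of them, with $\langle\xi_k\xi_j\rangle=\Gamma_{jk}/\kappa$. Since $\xi_j^2=0$, a polynomial $X$ at $a_j$ becomes $X+\xi_j\partial_\Phi X$, where $\partial_\Phi=\sum_u\Phi(u)\partial/\partial\psi_u$.

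The polynomials at the cores all have the parity of $|U|+1$. If they are even, (7.2) holds with $\alpha_i=|\langle X_i\rangle_{R_\circ}|$. If they are odd, it holds with $\alpha_i=|\kappa|^{-1/2}|\langle\partial_\Phi X_i\rangle_{R_\circ}|$, because $|\operatorname{Pf}\Gamma|=1$.

Combine (3.6), (7.1) and (7.2). The case of two equal odd gaps shows that $\omega(O_i)$ exists and equals $C_2^{1/2}\alpha_i$. The general case then gives (2.2) and, since $\eta$ is arbitrarily small, (2.3).

**Step 3.** *Vanishing and non-vanishing.* Suppose that $|U|$ is odd. By (3.2), $Z(0,x)\le\omega(U,U+x)$. So the odd gap $U$ has $\omega(U)^2\ge C_2>0$.

Suppose that $|U|$ is even. In case (N), the polynomial $X_O$ of an odd gap is odd, so $\omega(O)=0$. In case (C), choose a vertex $u$ of $G$ with $\Phi(u)\ne0$. Then $u\notin U$, and the odd gap $O=U\cup\{u\}$ satisfies, by (3.2) and (3.4),
$$\omega(O,O+x)\ge Z(0,x)\,|R(u,u+x)|.$$
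By (6.3), the last factor tends to $\Phi(u)^2/|\kappa|$. So $\omega(O)>0$.

In view of Proposition 4.3, it remains to pass from an odd gap to a single monomer.

**Step 4.** *Single monomers.* Let $O$ be odd, and put $O'=O+x$. Superimpose a perfect matching of $G_n\setminus(O\cup O')$ on a perfect matching of $G_n$. The resulting paths pair up the vertices of $O\cup O'$, so one of them joins some $u\in O$ to some $v\in O'$. Exchanging the two matchings along it preserves weights, and is injective for given $u$ and $v$. Hence
$$\omega(O,O')\le\sum_{u\in O,\ v\in O'}\omega(u,v)\,\omega(O\setminus u,\,O'\setminus v).$$
Let $x\to\infty$ and use Step 2. We get $\omega(O)\le\sum_{u\in O}\omega(u)\,\omega(O\setminus u)$. So $\omega(O)>0$ implies $\omega(u)>0$ for some $u\in O$. $\square$

*Proof of Corollary 2.4.* The graph $G_1$ has two vertices, joined by four edges of weights $a_0,a_1,c_0,c_1$, one in each class. Orient the horizontal edges to the right and the columns alternately up and down; this determines the orientation of the diagonals. With a suitable labeling of the weights,
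$$P(\theta)=4b_0b_1\sin^2\theta_2+\big|a_0-c_0e^{i\theta_2}-e^{-i\theta_1}(a_1+c_1e^{-i\theta_2})\big|^2 .$$
A zero requires either $\theta_2=0$ and $|a_0-c_0|=a_1+c_1$, or $\theta_2=\pi$ and $|a_1-c_1|=a_0+c_0$. These conditions exclude each other, and each determines $\theta_1$. At the zero, the expression inside the modulus has nonzero derivative in $\theta_1$, so the Hessian is positive definite.

For unit weights we are in case (a) of Theorem 2.1. The tori are vertex transitive, so all vertices have the same $\omega(u)$. $\square$

## 8. The proof of Theorem 2.3

In case (N), Steps 1–3 of Section 7 and Lemma 4.2 use only three facts about expectations: Lemma 3.1, the change of measure (3.4), and the factorization (4.3). We prove these facts for the interacting model. The core $U$, and hence its parity, stays the same.

For a matrix $A$ and an edge $e=uv$ of $G$, put $\epsilon_e=-A(u,v)\psi_u\psi_v$. Inserting $\prod_{e\in Y}\epsilon_e$ in a Grassmann integral selects the matchings containing $Y$. The interaction weight is $\prod_Y(1+t_Y1_{Y\subset M})$, where $t_Y=e^{\lambda J_Y}-1$. Expand this product, and split each family of sets $Y$ into connected families, two sets being adjacent if they share an edge. Since $\epsilon_e^2=0$, the interaction amounts to inserting $e^{\mathcal V(A)}$, where
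$$\mathcal V(A)=\sum_{\mathcal Y\text{ connected}}\ \prod_{Y\in\mathcal Y}t_Y\prod_{e\in\bigcup\mathcal Y}\epsilon_e=\sum_T\mathcal V_T\psi_T .$$

By Lemma 4.1 there are $c$ and $\xi$ such that, for all the matrices of Section 4,
$$\sum_v|R(u,v)|e^{c|u-v|}\le\xi^2/4.\tag{8.1}$$
At most $C^j$ connected families with $j$ members touch a given vertex, and each has $O(j)$ vertices and diameter $O(j)$. So for small $|\lambda|$,
$$\sum_{T\ni v}|\mathcal V_T|\,\xi^{|T|}e^{c\operatorname{diam}T}\le1 .\tag{8.2}$$

**Lemma 8.1.** *Suppose that $R$ and $\mathcal V$ satisfy (8.1) and (8.2), and that $\mathcal V$ has finitely many terms. Then $\langle e^{\mathcal V}\rangle_R\ne0$, and $\mathsf r(S)=\langle\psi_Se^{\mathcal V}\rangle_R/\langle e^{\mathcal V}\rangle_R$ satisfies $|\mathsf r(S)|\le\xi^{|S|}$.*

*If two such systems agree on a set $D$ as in (4.2), then, after decreasing $c$,*
$$|\mathsf r(S)-\mathsf r'(S)|\le C\xi^{|S|}e^{-c\delta(S)},\qquad\delta(S)=\min_{u\in S}\delta(u).\tag{8.3}$$

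*Proof.* We use an equation of Kirkwood–Salsburg type. Let $\mathsf s(S)=\langle\psi_Se^{\mathcal V}\rangle_R$, and choose some $u$ in each nonempty $S$. Wick's rule gives
$$\mathsf s(S)=\sum_{v\in S\setminus u}\pm R(u,v)\,\mathsf s(S\setminus\{u,v\})+\sum_v\sum_{T\ni v}\pm R(u,v)\mathcal V_T\,\mathsf s\big((S\setminus u)\cup(T\setminus v)\big),$$
where terms in which the union is not disjoint are omitted.

Call the right side $\mathcal T\mathsf s(S)$, and put $\mathcal T\mathsf s(\emptyset)=0$. By (8.1) and (8.2), $\mathcal T$ has norm at most $1/2$ for the norm $\sup_S\xi^{-|S|}|\mathsf s(S)|$. This norm of $\mathsf s$ is finite, because $\mathcal V$ has finitely many terms and $|\langle\psi_S\rangle_R|\le\xi^{|S|}$. Hence $|\mathsf s(S)|\le\xi^{|S|}|\mathsf s(\emptyset)|$. If $\mathsf s(\emptyset)$ vanished, so would $\mathsf s$, contradicting $\langle e^{-\mathcal V}e^{\mathcal V}\rangle_R=1$.

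For (8.3), write $\mathsf r-\mathsf r'=\mathcal T(\mathsf r-\mathsf r')+(\mathcal T-\mathcal T')\mathsf r'$ on subsets of $D$, and use the bound just proved on all other sets. By (4.2), (8.1) and (8.2), the last term is $O(\xi^{|S|}e^{-c\delta(S)})$. In each term of $\mathcal T$, the quantity $\delta(S)$ decreases by at most $|u-v|+\operatorname{diam}T$. So $\mathcal T$ still contracts by $1/2$ when the weight $e^{c\delta(S)}$ is included in the norm. This gives (8.3). $\square$

By (8.3), the expectations converge when $\mathcal V(A)$ is truncated to larger and larger boxes. Denote the limit by $\langle\cdot\rangle^\lambda_A$. It satisfies the same bounds, and it factors over direct sums. It is continuous in $\lambda$, because $\mathcal T$ is.

This expectation extends to *quasi-local* series $X=\sum X_S\psi_S$. These are the series with $\sum_S|X_S|\xi^{|S|}e^{c\operatorname{rad}S}<\infty$, where $\operatorname{rad}S$ is the largest distance from a point of $S$ to a given center. They form a Banach algebra. If $A'-A$ has finite support, then
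$$\mathcal I(A,A')=\mathcal Q(A'-A)+\mathcal V(A')-\mathcal V(A)$$
is quasi-local, by (8.2). Replace $\mathcal Q(A'-A)$ by $\mathcal I(A,A')$ throughout Section 3. The three facts then follow.

*Lemma 3.1.* Each of the four interacting Grassmann integrals on $G_n$ is a signed count of matchings, so it is bounded by the partition function. By (8.3), the four normalized expectations have the same limit. The earlier proof applies, with no singular term.

*Change of measure.* Formula (3.4), applied with truncated interactions, gives in the limit
$$\langle Xe^{\mathcal I(A,A')}\rangle_A^\lambda=\langle e^{\mathcal I(A,A')}\rangle^\lambda_A\,\langle X\rangle^\lambda_{A'}.$$
Taking $X=e^{-\mathcal I(A,A')}$ shows that the first factor on the right is nonzero. In particular $Z(\mathbf a)\ne0$ for large $d$.

*Factorization.* Discard the terms of the observables that reach farther than $d/6$ from their center. These include all terms of $\mathcal V$ that meet two of the local modifications. The cost is $O(e^{-cd})$. Then apply (8.3), comparing with a direct sum of copies of $A_\circ$ and $K$. This gives (4.3). The same argument separates the distant pairs in Step 1.

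Thus (2.2) and part (b) of Theorem 2.1 hold, with error bounds uniform for small $|\lambda|$. In particular $\omega(u)^2$ is a uniform limit of the functions $\omega(u,u+x)$, each of which is continuous in $\lambda$. So $\omega(u)$ is continuous in $\lambda$. There are finitely many orbits of vertices, and hence after decreasing $\lambda_0$ every positive $\omega(u)$ stays positive. This proves part (a). $\square$

## 9. Concluding remarks

The factorization of the multiplicative constant found in [7] does not depend on the presence of charges. In all three regimes it has the same two sources: the behavior of $R$ near a gap is that of a single core, and the estimate (7.1) is uniform enough to let pairs of cores be separated. At criticality the Coulomb products of [7] reappear, summed over the signs of the charges that the lattice no longer determines.

Several questions are not settled here. Our constants $\omega(O)$ are defined by convergent limits, and we have no closed form for them. In the confined regime we obtain exponential decay but not its exact rate. Finally, Theorem 2.3 does not cover the critical surface, where we expect (2.3) to survive weak interactions after a shift of the weights.
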